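\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calQ}{\mathcal{Q}}
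\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}

\begin{document}
\title{$L^{p}$ improving inequalities for quadratic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine all $L^{p}\to L^{q}$ bounds, endpoints included, for convolution with an arbitrary quadratic surface and, more generally, with an arbitrary translation-dilation invariant surface of degree at most four.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{$L^{p}$ improving inequalities}
Convolution with a measure on a curved submanifold of Euclidean space can map $L^{p}$ into $L^{q}$ for some $q>p$.
The \emph{$L^{p}$ improving problem} asks for all such pairs of exponents.
It is well understood for curves, but in general dimension and codimension it has remained open even for graphs of quadratic maps.
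We solve it for these graphs and for some of their analogues of higher degree.

\begin{definition}
\label{def:TDI}
Let $\gamma:\R^{k}\to\R^{c}$, $c\geq 1$, be a map whose components are linearly independent homogeneous polynomials with degrees between $2$ and $D$.
We call $\gamma$ \emph{translation-dilation invariant (TDI) of degree at most $D$} if every first order derivative of a component is a linear combination of the components and of linear functions.

Let $\sigma$ be the image of the Lebesgue measure on the unit ball $\B\subset\R^{k}$ under $\xi\mapsto(\xi,\gamma(\xi))$.
The \emph{type set} of $\gamma$ consists of the points $(1/p,1/q)\in[0,1]^{2}$ for which
\begin{equation}
\label{eq:conv}
\norm{f*\sigma}_{L^{q}(\R^{k+c})}\lesssim\norm{f}_{L^{p}(\R^{k+c})}.
\end{equation}
\end{definition}

Every tuple of linearly independent quadratic forms is TDI.
Linear independence is no restriction, since a surface inside a hyperplane admits no estimate with $q>p$.

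The type set contains the diagonal $p=q$ and, by translation invariance, no points with $p>q$.
For $1\leq p<q\leq\infty$ we use throughout the parameters
\begin{equation}
\label{eq:st}
s:=\frac{1-1/p}{1/p-1/q},
\quad
t:=\frac{1/q}{1/p-1/q},
\quad\text{so that}\quad
\Bigl(\frac1p,\frac1q\Bigr)=\frac{(1+t,\,t)}{1+s+t}.
\end{equation}
Duality exchanges $s$ and $t$.
Testing \eqref{eq:conv} on small balls shows that $s,t\geq c/k$ is necessary.
The following cases have been studied most.

\subsubsection{Hypersurfaces}
If $c=1$ and $\gamma$ is a nondegenerate quadratic form, then the conditions $s,t\geq 1/k$ are also sufficient.
This goes back to Strichartz \cite{Str70} and Littman \cite{Lit73}.

\subsubsection{Curves}
For $k=1$ the only TDI example is the moment curve.
Its type set is a trapezoid, found by Christ \cite{Chr98}, with strong type endpoints due to Stovall \cite{Sto09}.
Tao and Wright \cite{TW03} treated arbitrary smooth families of curves up to endpoints; for endpoint results in the polynomial case see \cite{CDSS20}.
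In these theorems, testing on a simple class of balls gives all the obstructions.
Christ \cite{Chr11} raised the question to what extent such tame examples suffice for submanifolds of higher dimension.

\subsubsection{Maximally curved quadratic surfaces}
Much of the work in higher codimension concerns quadratic surfaces for which the corner $s=t=c/k$ is attained.
Families of examples appear in \cite{DG91,Ric97,Obe08,Gre21}.
Gressman \cite{Gre23} characterized these surfaces by a condition on Newton diagrams, taken over all orthonormal bases.

\subsection{Polynomials with high visibility}
In his proof of the endpoint multilinear Kakeya inequality, Guth \cite{Gut10} constructed algebraic hypersurfaces that attach to each point a convex body of prescribed volume.
B\'ezout's theorem prevents these bodies from being thin too often along any given variety.
The construction was simplified by Carbery and Valdimarsson \cite{CV13} and applied to Brascamp--Lieb inequalities by Zhang \cite{Zha18}.
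Zorin-Kranich \cite{ZK20} kept the bodies inside a fixed ball and used them as test sets in a local Brascamp--Lieb inequality.
This removed the need for a scaling relation among the exponents.

These tools were brought to the $L^{p}$ improving problem by Gressman \cite{Gre21,Gre22}.
The testing theorem of \cite{Gre22} gives a necessary and sufficient condition for the boundedness of algebraic Radon-like transforms, provided that the exponents satisfy a scaling relation.
For \eqref{eq:conv}, that relation is $t=c/k$ or, dually, $s=c/k$.
To our knowledge, \cite{Gre22,Gre23} are the strongest general results available for $k\geq 2$.
A type set need not meet either of these two lines, see the example after Corollary~\ref{cor:monomial}.

\subsection{Main result}
A \emph{body} is a compact convex set with non-empty interior that is symmetric about the origin.
For bodies $K,L\subset\R^{k}$ let
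\begin{equation}
\label{eq:C}
\calC(K,L):=\conv\{\partial_{w_{1}}\dotsm\partial_{w_{d}}\gamma(0) : d\geq 2,\ w_{1}\in K,\ w_{2}\in L,\ w_{3},\dotsc,w_{d}\in K\cup L\}.
\end{equation}
If $\gamma$ is quadratic, this is the convex hull of the image of $K\times L$ under the bilinear map $\nabla^{2}\gamma$.

Let $\bu,\bv$ be orthonormal bases of $\R^{k}$.
Consider all tuples $(\mu_{l},\nu_{l})_{l=1}^{c}$ of pairs of non-zero multi-indices such that the vectors $\partial_{\bu}^{\mu_{l}}\partial_{\bv}^{\nu_{l}}\gamma(0)$ form a basis of $\R^{c}$.
The \emph{Newton polyhedron} $\calN(\bu,\bv)$ is the convex hull of the union of the corresponding orthants $\sum_{l}(\mu_{l},\nu_{l})+[0,\infty)^{2k}$.
We write $(s\one,t\one)$ for the point whose first $k$ coordinates are $s$ and whose last $k$ coordinates are $t$.

\begin{theorem}
\label{thm:main}
Let $\gamma$ be TDI of degree at most $4$, for instance any tuple of linearly independent quadratic forms.
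For $1\leq p<q\leq\infty$ the following are equivalent.
\begin{enumerate}
\item[(i)] The estimate \eqref{eq:conv} holds.
\item[(ii)] For all bodies $K,L\subset\B$ we have $\abs{K}^{s}\abs{L}^{t}\lesssim\abs{\calC(K,L)}$.
\item[(iii)] For all orthonormal bases $\bu,\bv$ we have $(s\one,t\one)\in\calN(\bu,\bv)$.
\end{enumerate}
The type set of $\gamma$ is a closed polygon with rational vertices.
\end{theorem}

Only finitely many different polyhedra occur in (iii).
The proof of (i)$\implies$(ii) uses only characteristic functions, so restricted weak type implies strong type.
For quadratic $\gamma$ and $s=t=c/k$, Theorem~\ref{thm:main} recovers the characterization in \cite{Gre23}.

We do not know whether Theorem~\ref{thm:main} holds in degrees $D\geq 5$.
On the line of duality we can treat all degrees, and there a necessary condition introduced by Oberlin \cite{Obe00} turns out to be sufficient.

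\begin{theorem}
\label{thm:dual}
Let $\gamma$ be TDI of any degree, $1\leq p<2$, and $q=p'$.
Then \eqref{eq:conv} holds if and only if $\sigma(E)\lesssim\abs{E}^{1/p-1/q}$ for all compact convex sets $E\subset\R^{k+c}$ with non-empty interior.
\end{theorem}

Here are two classes in which the answer takes a closed form.
In both statements, $S$ ranges over the non-empty subsets of $\{1,\dotsc,k\}$.

\begin{corollary}
\label{cor:monomial}
Let $\gamma(\xi)=(\xi^{m})_{m\in\calM}$ be a TDI tuple of monomials, and let
\[
\Delta:=\max_{i}\sum_{m\in\calM}m_{i},
\qquad
\rho:=\max_{S}\frac{\#\{m\in\calM : \supp m\subset S\}}{\#S}.
\]
Suppose that $\gamma$ has degree at most $4$, or that $\calM$ is invariant under a transitive group of permutations of the variables.
Then, for $p<q$, the estimate \eqref{eq:conv} holds if and only if $\min(s,t)\geq\rho$ and $s+t\geq\Delta$.
\end{corollary}

For example, $\gamma=(\xi_{1}^{2},\xi_{1}\xi_{2},\xi_{2}^{2},\xi_{2}\xi_{3})$ has $\Delta=4$ and $\rho=3/2>4/3=c/k$.
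Its type set is the closed trapezoid with vertices $(0,0)$, $(\frac12,\frac3{10})$, $(\frac7{10},\frac12)$, and $(1,1)$.

\begin{corollary}
\label{cor:diagonal}
Let $\gamma(\xi)=\sum_{i=1}^{k}\xi_{i}^{2}a_{i}$, where the vectors $a_{i}$ span $\R^{c}$.
Then, for $p<q$, the estimate \eqref{eq:conv} holds if and only if
\[
\min(s,t)\geq\max_{S}\frac{c-\dim\operatorname{span}\{a_{i} : i\notin S\}}{\#S}.
\]
\end{corollary}

\subsection{An inequality for Radon-like transforms}
We deduce these results from an estimate for a larger class of operators.
Call a polynomial on $\R^{a}\times\R^{b}$ \emph{pure} if it has the form $P(x)+Q(y)$.

\begin{definition}
\label{def:phase}
A \emph{TDI phase} is a map $\phi:\R^{a}\times\R^{b}\to\R^{c}$, $c\geq 1$, with the following properties.
Its components are linearly independent homogeneous polynomials, they vanish on $\{x=0\}\cup\{y=0\}$, and each of their first order derivatives is a linear combination of the components plus a pure polynomial.
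\end{definition}

For non-negative functions $f,g$ let
\[
\Lambda(f,g):=\int_{\B\times\B\times\R^{c}}f(x,z)\,g(y,z+\phi(x,y))\dif x\dif y\dif z.
\]
For bodies $K\subset\R^{a}$ and $L\subset\R^{b}$, let $\calC(K,L)$ be the convex hull of the vectors
\begin{equation}
\label{eq:generators}
\partial_{u_{1}}\dotsm\partial_{u_{i}}\partial_{v_{1}}\dotsm\partial_{v_{j}}\phi(0),
\qquad i,j\geq 1,\quad u_{1},\dotsc,u_{i}\in K,\quad v_{1},\dotsc,v_{j}\in L,
\end{equation}
where the $u$'s act on $x$ and the $v$'s on $y$.
By linear independence, $\calC(K,L)$ is a body.
Let $\calC_{1}(K,L)$ be the convex hull of those vectors \eqref{eq:generators} for which $\min(i,j)=1$.

\begin{theorem}
\label{thm:phase}
Let $\phi$ be a TDI phase and $1\leq p<q\leq\infty$.
Consider the estimate
\begin{equation}
\label{eq:Lambda}
\Lambda(f,g)\lesssim\norm{f}_{p}\norm{g}_{q'}.
\end{equation}
\begin{enumerate}
\item[(a)] If \eqref{eq:Lambda} holds for characteristic functions, then $\abs{K}^{s}\abs{L}^{t}\lesssim\abs{\calC(K,L)}$ for all bodies $K,L$ in the unit balls.
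\item[(b)] If $\abs{K}^{s}\abs{L}^{t}\lesssim\abs{\calC_{1}(K,L)}$ for all bodies $K,L$ in the unit balls, then \eqref{eq:Lambda} holds for all $f,g\geq 0$.
\end{enumerate}
\end{theorem}

The two conditions coincide if no monomial of $\phi$ has degree at least $2$ in both $x$ and $y$.
So Theorem~\ref{thm:phase} is sharp for all TDI phases of degree at most $3$.
This includes all bilinear phases, that is, all plane transforms whose slopes are restricted to a linear space of matrices.

If $\gamma$ is TDI, then
\begin{equation}
\label{eq:phi-gamma}
\phi(x,y):=\gamma(y-x)-\gamma(y)-\gamma(-x)
\end{equation}
is a TDI phase, and the two definitions of $\calC(K,L)$ agree.
Moreover, \eqref{eq:conv} is equivalent to \eqref{eq:Lambda}.
Indeed,
\[
\langle f*\sigma,g\rangle=\int_{\abs{x-y}\leq 1}f(x,z)\,g(y,z+\gamma(y-x))\dif x\dif y\dif z,
\]
and measure preserving shears in the arguments of $f$ and $g$ turn $\gamma(y-x)$ into $\phi(x,y)$.
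By homogeneity, the radius of the balls in the definition of $\Lambda$ is immaterial.
The region $\{\abs{x-y}\leq 1\}$ contains a product of two balls, and it is covered by boundedly overlapping diagonal translates of a larger such product.
The contributions of these translates can be summed by H\"older's inequality, because $1/p+1/q'\geq 1$.

\begin{proof}[Proof of (i)$\iff$(ii) in Theorem~\ref{thm:main} assuming Theorem~\ref{thm:phase}]
Part (a) gives (i)$\implies$(ii).
Suppose that (ii) holds.
Given bodies $K,L\subset\B$, let $K':=K\cap L$ and $L':=\conv(K\cup L)$.
We claim that
\begin{equation}
\label{eq:nested}
\calC(K',L')\subset\calC_{1}(K,L).
\end{equation}
By multilinearity, it suffices to consider $\partial_{w_{1}}\dotsm\partial_{w_{d}}\gamma(0)$ with $w_{1}\in K\cap L$ and with each of $w_{2},\dotsc,w_{d}$ taken from $K$ or from $L$.
Since $d\leq 4$, one of the two bodies, say $L$, supplies at most one of $w_{2},\dotsc,w_{d}$.
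We regard $w_{1}$ as an element of $L$ if $L$ supplies none, and as an element of $K$ otherwise.
Then exactly one of the $d$ vectors comes from $L$, which proves \eqref{eq:nested}.

We have $\abs{K'}\abs{L'}\sim\abs{K}\abs{L}$ by \eqref{eq:modular} below, and $\abs{K},\abs{L}\leq\abs{L'}$.
Hence
\begin{equation}
\label{eq:rearrange}
\abs{K}^{s}\abs{L}^{t}\lesssim\abs{K'}^{\min(s,t)}\abs{L'}^{\max(s,t)}.
\end{equation}
Since \eqref{eq:C} is symmetric in its arguments, (ii) bounds the right-hand side by a multiple of $\abs{\calC(K',L')}$.
By \eqref{eq:nested}, part (b) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dual} assuming Theorem~\ref{thm:phase}]
Necessity follows from the bounds $\one_{E-E}*\sigma\geq\sigma(E)\one_{E}$ and $\abs{E-E}\lesssim\abs{E}$.

For the converse, note that $s=t$ and $1/p-1/q=1/(1+2s)$.
Let $G\subset\B$ be a body.
By Taylor's formula, the graph of $\gamma$ over $G$ lies in $G\times\calC(G,G)$.
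The hypothesis for this set gives $\abs{G}^{2s}\lesssim\abs{\calC(G,G)}$.

Now let $K,L\subset\B$ be bodies.
Diagonalizing their John ellipsoids simultaneously, we find a basis $e_{1},\dotsc,e_{k}$ of determinant $1$ and numbers $\alpha_{i},\beta_{i}>0$ with
\[
\alpha_{i}e_{i}\in K,\quad\beta_{i}e_{i}\in L,\quad\prod_{i}\alpha_{i}\sim\abs{K},\quad\prod_{i}\beta_{i}\sim\abs{L}.
\]
The body $G:=\conv\{\pm\sqrt{\alpha_{i}\beta_{i}}\,e_{i}\}$ lies in $\B$, and $\abs{G}^{2}\sim\abs{K}\abs{L}$.
Given indices $i_{1},\dotsc,i_{d}$ with $d\geq 2$, order them so that $\alpha_{i}/\beta_{i}$ is largest at $i_{1}$ and smallest at $i_{d}$.
Then
\[
(\alpha_{i_{1}}\beta_{i_{2}}\dotsm\beta_{i_{d}})\,(\alpha_{i_{1}}\dotsm\alpha_{i_{d-1}}\beta_{i_{d}})\geq\prod_{l=1}^{d}\alpha_{i_{l}}\beta_{i_{l}},
\]
so one of the two brackets is at least $\prod_{l}\sqrt{\alpha_{i_{l}}\beta_{i_{l}}}$.
It follows that $\calC(G,G)\subset\calC_{1}(K,L)$, and part (b) applies.
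\end{proof}

Our proof of Theorem~\ref{thm:phase}(b) follows the plan of \cite{ZK20}: we build a field of convex bodies from a weight, apply the local hypothesis to the bodies at each point, and sum with B\'ezout's theorem.
It differs from \cite{Gre22} in that \emph{both} functions $f$ and $g$ receive a field of bodies.
Along a fiber on which $f$ is constant, the body of $f$ is fixed while the osculating flag of the incidence relation turns.
B\'ezout's theorem also limits this turning, no matter how irregular the field is.
This yields a body $L$ whose one-sided derivatives \eqref{eq:generators} lie in the graded pieces of the body of $f$.
In the same way $g$ yields a body $K$.
A third use of B\'ezout's theorem, on the whole incidence manifold, shows that the two fields overlap enough for these inclusions to be combined.

Section~\ref{sec:fields} sets up the fields, and Section~\ref{sec:proof} proves Theorem~\ref{thm:phase}.
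The remaining assertions of Theorem~\ref{thm:main} and the corollaries are proved in Section~\ref{sec:newton}.

\subsection{Notation}
We write $\B$ for the Euclidean unit ball in any dimension and $\abs{\cdot}$ for the Lebesgue measure of a set.
The constant $C$ and the constants implicit in $\lesssim$ and $\sim$ may depend on the dimensions, on $\gamma$ or $\phi$, on the exponents, and on the constants in the hypotheses.
They never depend on functions or bodies.

For a body $K\subset X\times Y$ we have
\begin{equation}
\label{eq:split}
\abs{K}\sim\abs{\{x : (x,0)\in K\}}\,\abs{\pr_{Y}K}.
\end{equation}
For ellipsoids the two sides agree up to a dimensional factor, and the general case follows from John's theorem.
Applying \eqref{eq:split} to $\{(v,u+v) : u\in K,\ v\in L\}$ gives
\begin{equation}
\label{eq:modular}
\abs{K\cap L}\,\abs{K+L}\sim\abs{K}\,\abs{L}.
\end{equation}
For a body $K$ in a graded space $W=\bigoplus_{d}W_{d}$ we write
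\[
W_{\leq d}:=\bigoplus_{j\leq d}W_{j},
\qquad
\gr_{d}K:=\pr_{W_{d}}(K\cap W_{\leq d}).
\]
Repeated use of \eqref{eq:split} shows that
\begin{equation}
\label{eq:gr}
\abs{K}\sim\prod_{d}\abs{\gr_{d}K}.
\end{equation}

\section{Fields with high visibility}
\label{sec:fields}

\subsection{Fields and B\'ezout's theorem}
We need to combine Guth's hypersurfaces with others and to pull them back by polynomial maps.
The following setting allows for both.

Let $F$ be a real polynomial on $\R^{n}\times\R^{m}$ and $h$ a Borel probability density on $\R^{m}$.
We think of $\{x : F(x,w)=0\}$ as a random hypersurface.
For $x\in\R^{n}$, take the measure $h\dif\calH^{m-1}$ on
\[
\{w : F(x,w)=0,\ \nabla_{w}F(x,w)\neq 0\}
\]
and let $\mu_{x}^{F,h}$ be its image under $w\mapsto\nabla_{x}F/\abs{\nabla_{w}F}\in\R^{n}$.

\begin{definition}
\label{def:field}
A \emph{field of degree at most $\delta$} on $\R^{n}$ is a family of measures $\mu_{x}=\int\mu_{x}^{F,h}\dif\tau(F,h)$ with finite first moments, where $\tau$ is a positive measure with $\int\deg_{x}F\dif\tau\leq\delta$.
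Its seminorms and unit balls are
\[
\s_{\mu,x}(v):=\int\abs{\langle\eta,v\rangle}\dif\mu_{x}(\eta),
\qquad
\B_{\mu,x}:=\{v\in\R^{n} : \s_{\mu,x}(v)\leq 1\}.
\]
\end{definition}

In our applications $\tau$ is a finite Borel measure on polynomials of bounded degree, with finitely many choices of $h$.
Sums and positive multiples of fields are fields, and their seminorms and degree bounds add and scale accordingly.
If $\Psi$ is a polynomial map into $\R^{n}$, then the polynomials $F(\Psi(y),w)$ define a field $\Psi^{*}\mu$ of degree at most $\delta\deg\Psi$, with
\begin{equation}
\label{eq:pullback}
\s_{\Psi^{*}\mu,y}(v)=\s_{\mu,\Psi(y)}(\partial_{v}\Psi(y)).
\end{equation}

The next lemma is an instance of the Kac--Rice formula.
For translates of fixed varieties it corresponds to \cite[Lemmas 3.2 and 3.4]{ZK20}, which build on \cite{Zha18}.

\begin{lemma}
\label{lem:bezout}
If $\mu$ is a field of degree at most $\delta$ on $\R^{n}$, then
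\[
\int_{\R^{n}}\frac{\dif x}{\abs{\B_{\mu,x}}}\lesssim\delta^{n}.
\]
\end{lemma}
\begin{proof}
The integrand vanishes where $\s_{\mu,x}$ is not a norm.
Elsewhere, $\B_{\mu,x}$ is the polar of the zonoid with support function $\s_{\mu,x}$, whose volume is $\frac{2^{n}}{n!}\int\abs{\det(\eta_{1},\dotsc,\eta_{n})}\dif\mu_{x}^{\otimes n}$.
By John's theorem, the product of the volumes of a body and its polar is $\gtrsim 1$.
Expanding each copy of $\mu_{x}$, we are left with showing that
\begin{equation}
\label{eq:kac-rice}
\int_{\R^{n}}\int\abs{\det(\eta_{1},\dotsc,\eta_{n})}\prod_{i=1}^{n}\dif\mu_{x}^{F_{i},h_{i}}(\eta_{i})\dif x\leq\prod_{i=1}^{n}\deg_{x}F_{i}.
\end{equation}
The left-hand side is an integral over the manifold of points $(x,w_{1},\dotsc,w_{n})$ with $F_{i}(x,w_{i})=0$ and $\nabla_{w_{i}}F_{i}\neq 0$ for all $i$.
Locally we can write $w_{i}=(w_{i}',\lambda_{i})$ with $\partial_{\lambda_{i}}F_{i}\neq 0$ and solve for $\lambda_{i}=\lambda_{i}(x,w_{i}')$.
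Then
\[
\frac{\dif\calH^{m_{i}-1}(w_{i})}{\abs{\nabla_{w_{i}}F_{i}}}=\frac{\dif w_{i}'}{\abs{\partial_{\lambda_{i}}F_{i}}},
\qquad
\nabla_{x}\lambda_{i}=-\frac{\nabla_{x}F_{i}}{\partial_{\lambda_{i}}F_{i}}.
\]
In the coordinates $(x,w_{1}',\dotsc,w_{n}')$ the integrand is therefore $\prod_{i}h_{i}(w_{i})$ times $\abs{\det(\nabla_{x}\lambda_{1},\dotsc,\nabla_{x}\lambda_{n})}$.
The latter factor is the Jacobian of the projection to $(w_{1},\dotsc,w_{n})$.
By the area formula, the left-hand side of \eqref{eq:kac-rice} is at most the expected number of nondegenerate solutions $x$ of the system $F_{i}(x,w_{i})=0$, $1\leq i\leq n$.
B\'ezout's theorem bounds this number by $\prod_{i}\deg_{x}F_{i}$.
\end{proof}

\subsection{Prescribing the volume}
We use Guth's visibility lemma \cite{Gut10} in the following form.
Let $\calQ_{R}$ be the set of unit lattice cubes in $\R^{n}$ within distance $R$ of the origin.
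Let $Z_{P}$ denote the zero set of a polynomial $P$, and $\mathbf{n}_{P}$ a unit normal at its smooth points.

\begin{theorem}[{\cite[Theorem 2.1]{ZK20}}]
\label{thm:vis}
Let $R>1$, and let $M:\calQ_{R}\to[0,\infty)$ have sum $1$.
Then there is a probability measure $\tau$ on non-zero polynomials of degree $\lesssim R$ such that, for every $Q\in\calQ_{R}$, the set
\[
B_{Q}:=\Bigl\{v\in\R^{n} : \int\int_{Z_{P}\cap Q}\abs{\langle\mathbf{n}_{P},v\rangle}\dif\calH^{n-1}\dif\tau(P)\leq 1\Bigr\}
\]
satisfies $B_{Q}\subset C\B$ and $R^{n}M(Q)\abs{B_{Q}}\lesssim 1$.
The constants depend only on $n$.
\end{theorem}

\begin{corollary}
\label{cor:vis}
Let $r>1$, and let $g$ be a probability density supported in $r\B\subset\R^{n}$ that is a finite linear combination of characteristic functions of dyadic cubes.
Then there is a field $\mu$ of degree $\lesssim r$ such that
\[
\B_{\mu,x}\subset C\B
\quad\text{and}\quad
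g(x)\abs{\B_{\mu,x}}\lesssim 1
\quad\text{for all }x\in r\B.
\]
\end{corollary}
\begin{proof}
Choose a power $\lambda\geq 1$ of $2$ such that $g$ is constant on $Q/\lambda$ for every unit lattice cube $Q$.
Apply Theorem~\ref{thm:vis} with $R=r\lambda$ and $M(Q)=\int_{Q/\lambda}g$.
Replacing each polynomial by its square-free part, we may assume that $\nabla P\neq 0$ at $\calH^{n-1}$-almost every point of $Z_{P}$.

Let $\mu$ be given by the polynomials $F(x,w)=P(\lambda x-w)$, the uniform density on $[-1,1]^{n}$, and the measure $\tau/\lambda$.
Its degree is $\lesssim R/\lambda=r$, and
\[
\s_{\mu,x}(v)=2^{-n}\int\int_{Z_{P}\cap(\lambda x+[-1,1]^{n})}\abs{\langle\mathbf{n}_{P},v\rangle}\dif\calH^{n-1}\dif\tau(P).
\]
This is finite, since the area of $Z_{P}$ in a cube of side $2$ is $\lesssim\deg P$.
If $\lambda x\in Q$, then $Q\subset\lambda x+[-1,1]^{n}$, so $\B_{\mu,x}\subset 2^{n}B_{Q}$.
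Finally, $g(x)=\lambda^{n}M(Q)\leq R^{n}M(Q)$.
\end{proof}

\subsection{Moving flags}
The next lemma says that a polynomial family of flags turns slowly on average, uniformly in the norm used to measure the turning.
Differential inequalities of a similar kind are used in \cite{Gre19,Gre23}.
The Gaussian computation in the proof is classical, see \cite{EK95}.

\begin{lemma}
\label{lem:flag}
Let $W=W_{1}\oplus\dotsb\oplus W_{D}$, and let $\Theta:\R^{n}\to GL(W)$ be a polynomial map.
Suppose that $S_{y,v}:=\Theta(y)^{-1}\partial_{v}\Theta(y)$ maps $W_{d}$ into $W_{d+1}$ for all $d$, where $W_{D+1}=0$.
Then for every body $E\subset W$ there is a field $\nu$ on $\R^{n}$ such that
\[
S_{y,v}\gr_{d}(\Theta(y)^{-1}E)\subset\gr_{d+1}(\Theta(y)^{-1}E)
\quad\text{for all }y\in\R^{n},\ v\in\B_{\nu,y},\ 1\leq d<D.
\]
The degree of $\nu$ is bounded in terms of $D$, $\dim W$, and $\deg\Theta$ only.
\end{lemma}
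\begin{proof}
Choose an inner product on $W$ whose unit ball $E_{0}$ satisfies $E_{0}\subset E\subset\sqrt{\dim W}E_{0}$.
Fix $d<D$ and a basis $e_{1},\dotsc,e_{l}$ of $W_{\leq d}$.
The polynomial map
\[
P(y):=\Theta(y)e_{1}\wedge\dotsb\wedge\Theta(y)e_{l}\in\textstyle\bigwedge^{l}W
\]
does not vanish anywhere.
Let $\nu_{d}$ be the field given by $F(y,w)=\langle P(y),w\rangle$, where $w$ is a standard Gaussian vector for the induced inner product on $\bigwedge^{l}W$.
Its degree is at most $l\deg\Theta$.
On the hyperplane $P(y)^{\perp}$, the Gaussian density is $(2\pi)^{-1/2}$ times the standard Gaussian density of that hyperplane.
Hence
\begin{equation}
\label{eq:gauss}
\s_{\nu_{d},y}(v)=\frac{1}{\pi}\,\frac{\dist(\partial_{v}P(y),\R P(y))}{\abs{P(y)}}.
\end{equation}

Fix $y$ and give $W$ the inner product with unit ball $\Theta(y)^{-1}E_{0}$.
The quantity \eqref{eq:gauss} does not depend on the basis, so we may take $e_{1},\dotsc,e_{l}$ orthonormal for this inner product.
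The product rule then gives
\[
\pi^{2}\s_{\nu_{d},y}(v)^{2}=\sum_{i=1}^{l}\dist(S_{y,v}e_{i},W_{\leq d})^{2}.
\]
Suppose that $\pi\sqrt{\dim W}\,\s_{\nu_{d},y}(v)\leq 1$, and let $e\in\Theta(y)^{-1}E\cap W_{\leq d}$.
Then there is $e'\in W_{\leq d}$ with
\[
S_{y,v}e-e'\in\Theta(y)^{-1}E_{0}\cap W_{\leq d+1}.
\]
The $W_{d+1}$ component of this vector is $S_{y,v}\pr_{W_{d}}e$, which therefore lies in $\gr_{d+1}(\Theta(y)^{-1}E)$.
Thus $\nu:=\pi\sqrt{\dim W}\sum_{d<D}\nu_{d}$ has the required property.
\end{proof}

\section{Proof of Theorem~\ref{thm:phase}}
\label{sec:proof}

\subsection{Necessity}
Let $\calC:=\calC(K,L)$.
Since $\phi$ vanishes on $\{x=0\}\cup\{y=0\}$ and $\sum_{i,j\geq 1}1/(i!\,j!)<3$, Taylor's formula gives $\phi(K\times L)\subset 3\calC$.
For $f=\one_{K\times\calC}$ and $g=\one_{L\times 4\calC}$, the estimate \eqref{eq:Lambda} becomes
\[
\abs{K}\abs{L}\abs{\calC}\lesssim(\abs{K}\abs{\calC})^{1/p}(\abs{L}\abs{\calC})^{1-1/q}.
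\]
By \eqref{eq:st}, this is the conclusion of part (a).

\subsection{Factorization}
From now on we assume the hypothesis of part (b).
Let
\[
\Omega:=\B\times\B\times[0,1]^{c},
\qquad
\pi_{1}(x,y,z):=(x,z),
\qquad
\pi_{2}(x,y,z):=(y,z+\phi(x,y)).
\]
The form $\Lambda$ is invariant under translations in $z$, the phase is bounded on $\B\times\B$, and $1/p+1/q'\geq 1$.
So it suffices to prove \eqref{eq:Lambda} with the domain of integration replaced by $\Omega$.

Choose $r>1$ with $\pi_{j}(\Omega)\subset(r-1)\B$ for $j=1,2$.
The exponents $p$ and $q'$ are finite.
By approximation and Fatou's lemma, we may assume that $g_{1}:=f^{p}$ and $g_{2}:=g^{q'}$ are probability densities as in Corollary~\ref{cor:vis}.
We regard them as functions on $\Omega$ by composing with $\pi_{1}$ and $\pi_{2}$.

As in \cite{CV13} and \cite[Proposition 3.1]{ZK20}, we split the estimate into an integral part and a pointwise part.
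We will construct measurable functions $G,G_{1},G_{2}\geq 0$ on $\Omega$ with
\begin{equation}
\label{eq:integral}
\int_{\Omega}(G+G_{1}+G_{2})\lesssim 1
\end{equation}
and
\begin{equation}
\label{eq:pointwise}
g_{1}^{1+t}g_{2}^{1+s}\lesssim G\,G_{1}^{t}\,G_{2}^{s}.
\end{equation}
This is enough, since by \eqref{eq:st} and H\"older's inequality
\[
\int_{\Omega}g_{1}^{1/p}g_{2}^{1/q'}
=\int_{\Omega}\bigl(g_{1}^{1+t}g_{2}^{1+s}\bigr)^{1/(1+s+t)}
\lesssim\int_{\Omega}\bigl(G\,G_{1}^{t}\,G_{2}^{s}\bigr)^{1/(1+s+t)}
\lesssim 1.
\]

\subsection{A moving frame}
Write $\R^{c}=V=V_{2}\oplus\dotsb\oplus V_{D}$, where $V_{d}$ corresponds to the components of $\phi$ of degree $d$.
The components of $\phi$ are linearly independent modulo pure polynomials.
So for each $\omega\in\R^{a}\times\R^{b}$ there is a unique linear map $N_{\omega}$ on $V$ such that $\partial_{\omega}\phi-N_{\omega}\phi$ has pure components.
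By uniqueness, $N_{\omega}$ depends linearly on $\omega$, maps $V_{d}$ into $V_{d+1}$, and commutes with every $N_{\omega'}$.

We identify $u\in\R^{a}$ with $(u,0)$ and $v\in\R^{b}$ with $(0,v)$, and put $H(u,v):=\partial_{u}\partial_{v}\phi(0)\in V_{2}$.
The operator $\partial_{u}\partial_{v}$ annihilates pure polynomials, so $\partial_{\omega}\partial_{u}\partial_{v}\phi=N_{\omega}\partial_{u}\partial_{v}\phi$.
Hence
\begin{equation}
\label{eq:hessian}
\partial_{u}\partial_{v}\phi(x,y)=e^{N_{(x,y)}}H(u,v),
\end{equation}
and the vector \eqref{eq:generators} equals $N_{u_{2}}\dotsm N_{u_{i}}N_{v_{2}}\dotsm N_{v_{j}}H(u_{1},v_{1})$.

At a point $(x,y,z)$ we parametrize tangent vectors by
\begin{equation}
\label{eq:frame}
(u,v,w)\mapsto\bigl(u,\ v,\ e^{N_{(x,y)}}w-\partial_{u}\phi(x,y)\bigr).
\end{equation}
The differentials of $\pi_{1}$ and $\pi_{2}$ send this vector to
\begin{align*}
\Theta_{1}(u,w)&:=\bigl(u,\ e^{N_{(x,y)}}w-\partial_{u}\phi(x,y)\bigr),\\
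\Theta_{2}(v,w)&:=\bigl(v,\ e^{N_{(x,y)}}w+\partial_{v}\phi(x,y)\bigr),
\end{align*}
respectively.
The linear maps \eqref{eq:frame}, $\Theta_{1}$, and $\Theta_{2}$ have determinant $1$ and depend polynomially on $(x,y)$.
By \eqref{eq:hessian}, the maps $S_{v}:=\Theta_{1}^{-1}\partial_{v}\Theta_{1}$ and $S_{u}':=\Theta_{2}^{-1}\partial_{u}\Theta_{2}$ are given by
\begin{equation}
\label{eq:S}
S_{v}(u,w)=(0,N_{v}w-H(u,v)),
\qquad
S_{u}'(v,w)=(0,N_{u}w+H(u,v)).
\end{equation}
We grade $\R^{a}\times V$ and $\R^{b}\times V$ by placing the first factor in degree $1$.
Then $S_{v}$ and $S_{u}'$ raise the degree by one.

\subsection{The bodies}
Let $\mu_{1}$ and $\mu_{2}$ be the fields that Corollary~\ref{cor:vis} provides for $g_{1}$ and $g_{2}$.
At each point $\zeta\in\Omega$ define
\begin{gather*}
A_{j}:=\Theta_{j}^{-1}\B_{\mu_{j},\pi_{j}(\zeta)}\quad(j=1,2),
\qquad
A:=\{(u,v,w) : (u,w)\in A_{1},\ (v,w)\in A_{2}\},\\
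K_{0}:=\gr_{1}A_{1}=\{u : (u,0)\in A_{1}\},
\qquad
L_{0}:=\gr_{1}A_{2}=\{v : (v,0)\in A_{2}\}.
\end{gather*}
By Corollary~\ref{cor:vis} we have
\begin{equation}
\label{eq:Aj}
g_{j}\abs{A_{j}}\lesssim 1,
\qquad
K_{0}\subset C\B,
\qquad
L_{0}\subset C\B.
\end{equation}
The hypothesis of part (b) will be applied to the smaller bodies
\begin{align}
\label{eq:K}
K&:=\{u\in K_{0} : S_{u}'\gr_{d}A_{2}\subset\gr_{d+1}A_{2}\text{ for }1\leq d<D\},\\
\label{eq:L}
L&:=\{v\in L_{0} : S_{v}\gr_{d}A_{1}\subset\gr_{d+1}A_{1}\text{ for }1\leq d<D\}.
\end{align}
All these bodies depend measurably on $\zeta$.
We set
\[
G:=\frac{1}{\abs{A}},
\qquad
G_{1}:=\frac{g_{1}}{\abs{L}},
\qquad
G_{2}:=\frac{g_{2}}{\abs{K}}.
\]

\subsection{Integral estimates}
\begin{proof}[Proof of \eqref{eq:integral}]
The field $\pi_{1}^{*}\mu_{1}+\pi_{2}^{*}\mu_{2}$ has degree $\lesssim 1$.
By \eqref{eq:pullback}, its unit ball at $\zeta$ lies in the image of $A$ under \eqref{eq:frame}.
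Lemma~\ref{lem:bezout} gives $\int_{\Omega}G\lesssim 1$.

Next fix $(x,z)\in\pi_{1}(\Omega)$ and let $y\in\B$ vary.
The body $E:=\B_{\mu_{1},(x,z)}$ does not depend on $y$, and $A_{1}=\Theta_{1}^{-1}E$.
Let $\nu$ be the field given by Lemma~\ref{lem:flag} for $E$ and the map $y\mapsto\Theta_{1}$.
Let $\Psi(y):=\pi_{2}(x,y,z)$.
Since $\partial_{v}\Psi=\Theta_{2}(v,0)$, the unit ball of $\Psi^{*}\mu_{2}$ at $y$ is $L_{0}$.
Hence the unit ball of $\nu+\Psi^{*}\mu_{2}$ lies in $L$.
This field has degree $\lesssim 1$, uniformly in $(x,z)$, so Lemma~\ref{lem:bezout} gives $\int_{\B}\abs{L}^{-1}\dif y\lesssim 1$.
Multiplying by $g_{1}(x,z)$ and integrating, we obtain $\int_{\Omega}G_{1}\lesssim 1$.

For $G_{2}$ we use the measure preserving coordinates $(x,y,z')$ with $z'=z+\phi(x,y)$.
Fix $(y,z')\in\pi_{2}(\Omega)$ and let $x$ vary.
Now $\B_{\mu_{2},(y,z')}$ is fixed, and Lemma~\ref{lem:flag} applies to this body and the map $x\mapsto\Theta_{2}$.
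The map $\Psi(x):=(x,z'-\phi(x,y))$ has $\partial_{u}\Psi=\Theta_{1}(u,0)$, so the unit ball of $\Psi^{*}\mu_{1}$ is $K_{0}$.
As before, the integral of $\abs{K}^{-1}$ over the part of the fiber in $\Omega$ is $\lesssim 1$.
Hence $\int_{\Omega}G_{2}\lesssim 1$.
\end{proof}

\subsection{Pointwise estimate}
\begin{lemma}
\label{lem:local}
At every point of $\Omega$ we have
\[
\abs{\calC_{1}(K,L)}\lesssim\frac{\abs{A_{1}}\abs{A_{2}}}{\abs{A}}.
\]
\end{lemma}
\begin{proof}
Let $M_{j}:=\pr_{V}A_{j}$ and $M:=M_{1}+M_{2}$.
The section of $A$ by $\{w=0\}$ is $K_{0}\times L_{0}$, and its projection to $V$ is $M_{1}\cap M_{2}$.
By \eqref{eq:split},
\[
\abs{A_{1}}\sim\abs{K_{0}}\abs{M_{1}},
\qquad
\abs{A_{2}}\sim\abs{L_{0}}\abs{M_{2}},
\qquad
\abs{A}\sim\abs{K_{0}}\abs{L_{0}}\abs{M_{1}\cap M_{2}}.
\]
Together with \eqref{eq:modular}, this shows that $\abs{M}\sim\abs{A_{1}}\abs{A_{2}}/\abs{A}$.

For $d\geq 2$ we have $\gr_{d}A_{j}=\gr_{d}M_{j}\subset\gr_{d}M$.
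Let $u\in K\subset\gr_{1}A_{1}$ and $v_{1},\dotsc,v_{d-1}\in L$.
By \eqref{eq:S} and \eqref{eq:L},
\[
N_{v_{d-1}}\dotsm N_{v_{2}}H(u,v_{1})=-S_{v_{d-1}}\dotsm S_{v_{1}}(u,0)\in\gr_{d}A_{1}.
\]
Similarly, for $v\in L\subset\gr_{1}A_{2}$ and $u_{1},\dotsc,u_{d-1}\in K$, it follows from \eqref{eq:S} and \eqref{eq:K} that
\[
N_{u_{d-1}}\dotsm N_{u_{2}}H(u_{1},v)=S_{u_{d-1}}'\dotsm S_{u_{1}}'(v,0)\in\gr_{d}A_{2}.
\]
These are all the vectors \eqref{eq:generators} with $\min(i,j)=1$.
Therefore $\calC_{1}(K,L)\subset\prod_{d=2}^{D}\gr_{d}M$, and by \eqref{eq:gr} this product has volume $\sim\abs{M}$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:pointwise}]
By \eqref{eq:Aj}, the hypothesis of part (b) applies to $K/C$ and $L/C$.
Using Lemma~\ref{lem:local} and then \eqref{eq:Aj} again, we get
\[
g_{1}g_{2}\abs{K}^{s}\abs{L}^{t}
\lesssim g_{1}g_{2}\abs{\calC_{1}(K,L)}
\lesssim\frac{g_{1}\abs{A_{1}}\,g_{2}\abs{A_{2}}}{\abs{A}}
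\lesssim G.
\]
Multiplying by $G_{1}^{t}G_{2}^{s}$ gives \eqref{eq:pointwise}.
This completes the proof of Theorem~\ref{thm:phase}.
\end{proof}

\begin{remark}
The argument also applies to an arbitrary polynomial phase $\phi$, if we take $V=V_{2}$ and $N=0$ and replace $H$ in \eqref{eq:S} by the mixed Hessian at $(x,y)$.
It then shows that \eqref{eq:Lambda} holds whenever
\[
\abs{K}^{s}\abs{L}^{t}\lesssim\abs{\conv\{\partial_{u}\partial_{v}\phi(x,y) : u\in K,\ v\in L\}}
\]
uniformly in $x,y\in\B$ and in bodies $K,L$ in the unit balls.
\end{remark}

\section{Newton polyhedra and examples}
\label{sec:newton}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}
The use of Newton polyhedra over all orthonormal bases is taken from \cite{Gre23}.

\begin{proof}[Proof of (ii)$\iff$(iii)]
Given orthonormal bases $\bu,\bv$ and $\alpha,\beta\in(0,1]^{k}$, let $K:=\conv\{\pm\alpha_{i}u_{i}\}$ and $L:=\conv\{\pm\beta_{i}v_{i}\}$.
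By John's theorem, every body in $\B$ contains a cross-polytope of this kind with comparable volume.
So (ii) is equivalent to its restriction to such pairs.
For them, $\calC(K,L)$ is the convex hull of the vectors $\pm\alpha^{\mu}\beta^{\nu}\partial_{\bu}^{\mu}\partial_{\bv}^{\nu}\gamma(0)$ with $\mu,\nu\neq 0$.
Hence
\begin{equation}
\label{eq:det}
\abs{\calC(K,L)}\sim\max_{(\mu_{l},\nu_{l})_{l=1}^{c}}\abs[\big]{\det\bigl(\partial_{\bu}^{\mu_{l}}\partial_{\bv}^{\nu_{l}}\gamma(0)\bigr)_{l=1}^{c}}\;\alpha^{\sum_{l}\mu_{l}}\beta^{\sum_{l}\nu_{l}}.
\end{equation}

Suppose that $(s\one,t\one)\notin\calN(\bu,\bv)$.
Then this point is strictly separated from $\calN(\bu,\bv)$ by a linear functional with coefficients $\lambda\in[0,\infty)^{2k}$.
Taking $(\alpha,\beta)=(\epsilon^{\lambda_{1}},\dotsc,\epsilon^{\lambda_{2k}})$ in \eqref{eq:det} and letting $\epsilon\to 0$, we see that (ii) fails.

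Suppose instead that $(s\one,t\one)\in\calN(\bu,\bv)$.
Then $(s\one,t\one)$ dominates, in each coordinate, a convex combination of exponents in \eqref{eq:det} with non-zero determinants.
The maximum is at least the corresponding geometric mean, so $\abs{\calC(K,L)}\gtrsim\prod_{i}\alpha_{i}^{s}\beta_{i}^{t}$.
The determinants involved stay away from zero in a neighborhood of $(\bu,\bv)$, so the constant is locally uniform.
Compactness of $O(k)\times O(k)$ now shows that (iii) implies (ii).
\end{proof}

It remains to describe the type set.
Only finitely many exponents occur in \eqref{eq:det}, so there are finitely many different polyhedra $\calN(\bu,\bv)$.
Each is rational and non-empty, with recession cone $[0,\infty)^{2k}$.
Hence the pairs $(s,t)$ that satisfy (iii) form a set $\conv F+[0,\infty)^{2}$, where $F\subset[0,\infty)^{2}$ is a non-empty finite set of rational points.
The map $(s,t)\mapsto(1/p,1/q)$ in \eqref{eq:st} is projective, and it sends the points at infinity on the two axes to $(0,0)$ and $(1,1)$.
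Together with the diagonal, the image of our set is therefore the convex hull of $(0,0)$, $(1,1)$, and the image of $F$.
This finishes the proof of Theorem~\ref{thm:main}.

\subsection{Monomial surfaces}
Grade $\R^{k}$ by its coordinate axes.
By \eqref{eq:gr}, each body $K\subset\B$ contains vectors $u^{1},\dotsc,u^{k}$ such that $u^{i}$ is supported on $\{1,\dotsc,i\}$, and
\begin{equation}
\label{eq:triangular}
\gr_{i}K=[-\alpha_{i},\alpha_{i}],
\qquad
u^{i}_{i}=\alpha_{i}\leq 1,
\qquad
\prod_{i}\alpha_{i}\sim\abs{K}.
\end{equation}
Define $v^{i}$ and $\beta_{i}$ in the same way for a body $L\subset\B$.
For $S\subset\{1,\dotsc,k\}$, let $K_{S,\epsilon}\subset\B$ be a coordinate box with sides $\sim\epsilon$ in the directions from $S$ and sides $\sim 1$ in the others.

\begin{proof}[Proof of Corollary~\ref{cor:monomial}]
For necessity we use Theorem~\ref{thm:phase}(a).
If $K=L=K_{\{i\},\epsilon}$, then the coordinate $m$ is $O(\epsilon^{m_{i}})$ on $\calC(K,L)$, which gives $s+t\geq\sum_{m}m_{i}$.
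If $K=K_{S,\epsilon}$ and $L=\B$, then the coordinate $m$ is $O(\epsilon)$ on $\calC(K,L)$ whenever $\supp m\subset S$.
This gives $s\geq\rho$, and by symmetry $t\geq\rho$.

For sufficiency, choose $i(m)\in\supp m$ for each $m\in\calM$.
List the variables of $\xi^{m}$ with multiplicity as $\xi_{i_{1}},\dotsc,\xi_{i_{d}}$, where $i_{1}=i(m)$.
Consider the vector
\[
\partial_{u^{i_{1}}}\partial_{v^{i_{2}}}\dotsm\partial_{v^{i_{d}}}\gamma(0)\in\calC_{1}(K,L).
\]
Its coordinate $m'$ is $m'!$ times the coefficient of $X^{m'}$ in $\langle u^{i_{1}},X\rangle\langle v^{i_{2}},X\rangle\dotsm\langle v^{i_{d}},X\rangle$.
In the lexicographic order with $X_{k}>\dotsb>X_{1}$, the leading monomial of this product is $X^{m}$.
So these vectors form a triangular matrix, and
\begin{equation}
\label{eq:monomial}
\abs{\calC_{1}(K,L)}\gtrsim\prod_{m\in\calM}\beta^{m}\,\frac{\alpha_{i(m)}}{\beta_{i(m)}}.
\end{equation}

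Suppose first that the degree is at most $4$.
By \eqref{eq:nested} and \eqref{eq:rearrange}, the hypothesis of Theorem~\ref{thm:phase}(b) follows once we show, for $K\subset L$ and $s\leq t$, that the right-hand side of \eqref{eq:monomial} can be made $\gtrsim\abs{K}^{s}\abs{L}^{t}$.
In this case $r_{i}:=\log(\beta_{i}/\alpha_{i})\geq 0$.
Let $i(m)$ minimize $r_{i}$ over $\supp m$.
Then
\[
\sum_{m}r_{i(m)}=\int_{0}^{\infty}\#\{m : \supp m\subset\{i : r_{i}>\lambda\}\}\dif\lambda\leq\rho\sum_{i}r_{i}.
\]
Hence the right-hand side of \eqref{eq:monomial} is at least
\[
\prod_{i}\beta_{i}^{\Delta}e^{-\rho r_{i}}\geq\prod_{i}\beta_{i}^{s+t}e^{-sr_{i}}\sim\abs{K}^{s}\abs{L}^{t}.
\]

Now suppose that $\calM$ has a transitive symmetry group, and let $K,L$ be arbitrary.
For every $i$ we have $\sum_{m}m_{i}=\Delta$ and $\sum_{m}m_{i}/\abs{m}=c/k$.
Choose $i(m)=i$ with probability $m_{i}/\abs{m}$ and take the geometric mean of \eqref{eq:monomial}.
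This gives
\[
\abs{\calC_{1}(K,L)}\gtrsim\abs{K}^{c/k}\abs{L}^{\Delta-c/k},
\]
and the same bound holds with $K$ and $L$ exchanged.
Since $\rho\geq c/k$ and $\Delta\geq 2c/k$, every pair with $\min(s,t)\geq\rho$ and $s+t\geq\Delta$ dominates a convex combination of $(c/k,\Delta-c/k)$ and $(\Delta-c/k,c/k)$.
So Theorem~\ref{thm:phase}(b) applies again.
\end{proof}

\subsection{Diagonal forms}
\begin{proof}[Proof of Corollary~\ref{cor:diagonal}]
Let $d(S):=c-\dim\operatorname{span}\{a_{i} : i\notin S\}$ and $\rho:=\max_{S}d(S)/\#S$.
We check condition (ii) of Theorem~\ref{thm:main}.
Necessity follows from $\abs{\calC(K_{S,\epsilon},\B)}\sim\epsilon^{d(S)}$ and symmetry.

For sufficiency, choose $u^{i}\in K$ as in \eqref{eq:triangular}.
Choose $v^{i}\in L$ using the reverse order of the coordinates, so that $v^{i}$ is supported on $\{i,\dotsc,k\}$.
Then $\partial_{u^{i}}\partial_{v^{i}}\gamma(0)=2\alpha_{i}\beta_{i}a_{i}$.
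Put $r_{i}:=-\log(\alpha_{i}\beta_{i})\geq 0$.
Select a basis $(a_{i})_{i\in I}$ of $\R^{c}$ greedily, in order of increasing $r_{i}$.
It has exactly $d(\{i : r_{i}>\lambda\})$ elements with $r_{i}>\lambda$, so
\[
\sum_{i\in I}r_{i}=\int_{0}^{\infty}d(\{i : r_{i}>\lambda\})\dif\lambda\leq\rho\sum_{i=1}^{k}r_{i}.
\]
Therefore $\abs{\calC(K,L)}\gtrsim\prod_{i\in I}\alpha_{i}\beta_{i}\gtrsim\abs{K}^{\rho}\abs{L}^{\rho}$.
\end{proof}

\end{document}
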